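# A proof of Gronwall's conjecture: an Abel-inverse theorem without the differential form

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gronwall conjectured in 1912 that a non-hexagonal planar 3-web has at most one linearization, up to projective transformations. We prove this conjecture in the holomorphic and real settings. In the real setting we need no differentiability: a homeomorphism that takes a linear 3-web to a linear 3-web is projective, unless both webs are dual to cubic curves. We deduce an analogue in every dimension, which says that the local incidence diagram underlying the Abel transform determines the curve, except for curves of arithmetic genus one.

## 1. Introduction

### 1.1 The problem

An *$N$-arc* $V=(V_1,\dots,V_N)$ in $\mathbb P^n=\mathbb P^n(\mathbb C)$, $n\ge 2$, consists of germs of smooth analytic curves that meet a hyperplane $H_0$ transversally at $N$ distinct points. A hyperplane $H$ near $H_0$ meets $V_i$ at one point $p_i(H)$. The fibres of the submersions
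$$p_i:(\check{\mathbb P}^n,H_0)\to V_i$$
are pieces of hyperplanes. They form the *linear web* dual to $V$, and every germ of holomorphic web by hyperplanes arises in this way.

The *Abel transform*, or trace, of holomorphic 1-forms $\omega_i$ on the $V_i$ is $\sum p_i^*\omega_i$. The Abel-inverse theorem says that $V$ is algebraic if it carries nonzero forms with zero trace. It goes back to Lie and was developed by Darboux, Griffiths [Gri] and Henkin–Passare [HP]. Weimann [We] gave a version for toric varieties. In these theorems a form with special trace is given in advance. We ask what the incidence diagram knows about $V$ when no form is given.

An *equivalence* $V\to\tilde V$ is an isomorphism of incidence diagrams. It consists of germs of biholomorphisms
$$\phi:(\check{\mathbb P}^n,H_0)\to(\check{\mathbb P}^n,\tilde H_0),\qquad h_i:V_i\to\tilde V_i,\qquad \tilde p_i\circ\phi=h_i\circ p_i .$$
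It is *projective* if $\phi$ is the germ of a projective transformation. In that case the dual transformation restricts to $h_i$ on each $V_i$.

For $n=2$ and $N=3$, an equivalence is a triple of maps $h_i$ that preserves collinearity. Three arcs of a cubic curve admit non-projective equivalences. Indeed, by Abel's theorem, collinearity on every cubic reads $u_1+u_2+u_3=0$ in suitable parameters. A 3-web with first integrals satisfying this relation is called *hexagonal*.

**Gronwall's conjecture** [Gro] asserts that a non-hexagonal 3-web has at most one linearization up to projective transformations. Equivalently, cubics give the only non-projective equivalences of plane 3-arcs.

### 1.2 Previous results

The history is surveyed in [A2].

- Kasner [K] proved uniqueness of the linearization for 4-webs.
- Graf and Sauer [GS] proved that the hexagonal linear 3-webs are those dual to cubics.
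- The number of inequivalent linearizations of a non-hexagonal 3-web was bounded by 17 (Bol [B]), by 16 (Borůvka), and by 15 (Grifone–Muzsnay–Saab [GMS], Goldberg–Lychagin [GL]). Vaona sketched a bound of 11.
- The conjecture was proved in several special cases by Bol. It was proved by Wang [Wa] when the web curvature vanishes to order three at a point. It was proved by Agafonov for webs with an infinitesimal symmetry [A1] and for webs containing two pencils of lines [A2].
- Dufour [D] showed that an equivalence of non-hexagonal webs that preserves one further projective invariant is projective.
- Agafonov [A2] showed that a smooth web with two inequivalent linearizations is analytic.

An early version of [A2] announced a counterexample. The later version treats the conjecture as open, and to our knowledge the general case has remained open.

### 1.3 New results

**Theorem 1 (Gronwall's conjecture, holomorphic case).** *If there is a non-projective equivalence between 3-arcs $V$ and $\tilde V$ in $\mathbb P^2$, then each of $V,\tilde V$ lies on a reduced cubic curve. In particular, the dual webs are hexagonal.*

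A *linear foliation* of an open set $U\subset\mathbb P^2(\mathbb R)$ is a continuous assignment of a line $\ell(x)\ni x$ to each $x\in U$, such that $\ell$ is constant on the component of $\ell(x)\cap U$ containing $x$. These components are the leaves. A *linear 3-web* is a triple of linear foliations whose lines are pairwise distinct at every point.

**Theorem 2 (Gronwall's conjecture, real and topological case).** *Let $U,\tilde U\subset\mathbb P^2(\mathbb R)$ be connected open sets carrying linear 3-webs. Let $\phi:U\to\tilde U$ be a homeomorphism that maps the leaves of the $i$-th foliation onto the leaves of the $i$-th foliation, for $i=1,2,3$. Then either $\phi$ is projective, or $\phi$ is real analytic and the lines of each web belong to a cubic curve of the dual plane.*

Call an $N$-arc *nondegenerate* if none of its branches lies in a hyperplane.

**Theorem 3 (all dimensions).** *Let $V,\tilde V$ be nondegenerate $N$-arcs in $\mathbb P^n$ with $N\ge n+1$. If there is a non-projective equivalence $V\to\tilde V$, then $N=n+1$, and each of $V,\tilde V$ lies on an irreducible curve of degree $n+1$ and arithmetic genus one.*

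The case $N\ge n+2$ is the classical extension of Kasner's theorem. The new case is $N=n+1$. The exceptional curves do admit non-projective equivalences, and nondegeneracy cannot be dropped when $n\ge3$ (see §5.3).

The next statement applies in particular to the Abel transform of [We] on a toric surface with a very ample line bundle.

**Corollary 4.** *Let $X$ be an irreducible projective surface with a very ample line bundle $L$. Let $V\subset X$ consist of $N\ge h^0(X,L)$ smooth curve germs meeting a member of $|L|$ transversally at distinct points, with no germ contained in a member of $|L|$. Let $(\tilde X,\tilde L,\tilde V)$ be another such triple. If $V$ is not contained in an algebraic curve, then every isomorphism of the two incidence diagrams is induced by an isomorphism $(X,L)\simeq(\tilde X,\tilde L)$.*

### 1.4 The method

Most earlier work studies the compatibility conditions of an overdetermined differential system. Our argument is global.

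We continue the graph of each $h_i$ in $\mathbb P^2\times\mathbb P^2$ as far as possible, obtaining three Riemann surfaces. If the equivalence is not projective, a point of the third graph is a *rational* function of the 2-jets of the first two. So fixing a point on one graph gives a global isomorphism between the other two Riemann surfaces. After uniformization, the collinearity relation becomes Möbius in each variable. This produces forms with zero trace, and the Abel-inverse theorem applies.

## 2. Classical facts

**Abel's theorem.** If an $N$-arc lies on a reduced curve $C\subset\mathbb P^n$ of degree $N$, then every section of the dualizing sheaf $\omega_C$ has zero trace.

**The Abel-inverse theorem** ([Gri]; [PP, Theorem 4.1.1]). Let $\omega_i\not\equiv0$ be holomorphic 1-forms on the branches of an $N$-arc $V$, with $\sum p_i^*\omega_i=0$. Then $V$ lies on a curve $C$ of degree $N$, and the $\omega_i$ are restrictions of a section of $\omega_C$. For degree reasons, $C$ is the Zariski closure of $V$.

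**The local fundamental theorem of projective geometry.** A smooth real, or holomorphic, diffeomorphism between connected open subsets of projective space of dimension at least 2 is projective if it maps pieces of lines to pieces of lines.

We also use the uniformization theorem and, in §5, Castelnuovo's genus bound.

In the holomorphic setting we fix small connected representatives of all germs, and we may move $H_0$ to a nearby hyperplane. By the identity theorem, this affects neither the non-projectivity of $\phi$ nor the algebraic equations satisfied by the $V_i$.

## 3. Proof of Theorem 1

Let $(\phi,h_i)$ be a non-projective equivalence. On each $V_i$ choose a local parameter $t_i$ that is the restriction of an affine coordinate of $\mathbb P^2$. We also write $t_i$ for $t_i\circ p_i$. Any two of $t_1,t_2,t_3$ are coordinates near $H_0$.

Put $Y=\mathbb P^2\times\mathbb P^2$. Let $f_i$ be the parametrization by $t_i$ of the graph of $h_i$. It is an injective holomorphic map from a disc to $Y$.

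### 3.1 Two graphs determine the third rationally

Write $s=t_1$, $t=t_2$, and
$$f_1(s)=([a(s)],[\tilde a(s)]),\qquad f_2(t)=([b(t)],[\tilde b(t)]).$$
Normalize each of the vectors $a,\tilde a,b,\tilde b\in\mathbb C^3$ to have one coordinate identically equal to 1.

The line with coordinates $(s,t)$ and its image under $\phi$ are represented by the cross products
$$\ell=a(s)\times b(t),\qquad \tilde\ell=\tilde a(s)\times\tilde b(t).$$
Let $|\cdot,\cdot,\cdot|$ denote the determinant. Since $(s,t)$ are coordinates, $\Delta=|\ell,\ell_s,\ell_t|$ does not vanish. Set
$$A=\frac{2|\ell,\ell_s,\ell_{st}|+|\ell,\ell_t,\ell_{ss}|}{\Delta},\qquad
B=\frac{2|\ell,\ell_t,\ell_{st}|+|\ell,\ell_s,\ell_{tt}|}{\Delta}.$$
Define $\tilde A,\tilde B$ from $\tilde\ell$ in the same way.

**Lemma 5.** *The function $B-\tilde B$ is not identically zero. Where it is nonzero,*
$$f_3\big(t_3(s,t)\big)=\Big(\big[\ell\times(\ell_s+m\ell_t)\big],\ \big[\tilde\ell\times(\tilde\ell_s+m\tilde\ell_t)\big]\Big),\qquad m=-\frac{A-\tilde A}{B-\tilde B}.\tag{1}$$

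*Proof.* A curve $t=t(s)$ is a line of $\check{\mathbb P}^2$ if and only if $|\ell,\dot\ell,\ddot\ell|=0$ along it, where
$$\dot\ell=\ell_s+t'\ell_t,\qquad \ddot\ell=\ell_{ss}+2t'\ell_{st}+t'^2\ell_{tt}+t''\ell_t .$$
The vectors $\ell,\ell_s,\ell_{ss}$ all annihilate $b$, so $|\ell,\ell_s,\ell_{ss}|=0$. Likewise $|\ell,\ell_t,\ell_{tt}|=0$. The equation of lines is therefore
$$t''+At'+Bt'^2=0.$$
Similarly, the curves that $\phi$ maps to lines are the solutions of $t''+\tilde At'+\tilde Bt'^2=0$.

The level curves of $t_3$ satisfy both equations. Their slope $m=t'$ is finite and nonzero, by transversality to the other two foliations. Subtracting the equations gives
$$(A-\tilde A)+(B-\tilde B)m=0 .$$
If $B\equiv\tilde B$, then $A\equiv\tilde A$. In that case $\phi$ maps lines to lines and is projective, contrary to the hypothesis. This proves the first claim and the formula for $m$.

Along a level curve of $t_3$, the line $\ell$ passes through a fixed point of $V_3$. That point is annihilated by the independent vectors $\ell$ and $\ell_s+m\ell_t$, so it is represented by their cross product. The same argument applies to $\tilde V_3$. ∎

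The lemma holds for every ordering of the three indices. Move $H_0$ so that all six functions corresponding to $B-\tilde B$ are nonzero at $H_0$. Translate the parameters so that $t_i(H_0)=0$.

### 3.2 Maximal continuation

We recall Weierstrass's *analytic configuration* (compare [Wy]). Let $\mathcal B$ be the set of pairs $(y,\beta)$, where $y\in Y$ and $\beta$ is an irreducible germ of analytic curve at $y$, possibly singular.

Let $G:R\to Y$ be a nonconstant holomorphic map from a connected Riemann surface. It has a lift $\hat G:R\to\mathcal B$, which sends $r$ to the point $G(r)$ together with the image of the germ $(R,r)$.

**Lemma 6.** *The set $\mathcal B$ is a Hausdorff one-dimensional complex manifold, with charts $\hat g$, where $g$ runs over the injective holomorphic maps from discs to $Y$. The projection $\mathcal B\to Y$ and all the lifts $\hat G$ are holomorphic.*

*Proof.* Every irreducible curve germ has an injective parametrization, namely its normalization. So the charts cover $\mathcal B$.

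Suppose that $g$ is injective and $\hat G(r)=\hat g(z)$. The universal property of normalization gives $G=g\circ k$ near $r$, with $k$ holomorphic and $k(r)=z$. Since $k$ is open, $\hat G=\hat g\circ k$ near $r$. This shows both that the charts are compatible and that every $\hat G$ is holomorphic. In the chart $\hat g$, the projection to $Y$ is $g$.

Points of $\mathcal B$ over different points of $Y$ are separated by the projection. Two distinct irreducible germs at the same point $y$ have representatives that meet only at $y$, so they have disjoint chart neighbourhoods. ∎

Let $\Sigma_i$ be the connected component of $\mathcal B$ containing the image of $\hat f_i$. We identify $V_i$ with an open disc in $\Sigma_i$ by means of $\hat f_i$.

**Lemma 7.** *Let $\{i,j,k\}=\{1,2,3\}$, and fix a sufficiently small value of $t_j$. The local map $t_i\mapsto t_k$ defined by collinearity extends to a biholomorphism $\Sigma_i\to\Sigma_k$.*

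*Proof.* By symmetry, take $(i,j,k)=(1,2,3)$ and fix $t=t_2$.

The function $s$ and the coordinates of $a,\tilde a$ are restrictions of rational functions on $Y$. They therefore extend meromorphically to $\Sigma_1$. Since $s$ is nonconstant, $d/ds$ preserves the field of meromorphic functions on $\Sigma_1$. Hence $a',a'',\tilde a',\tilde a''$ extend as well.

With $t$ fixed, the right side of (1) is a rational expression in these functions, with constant coefficients. Its denominators and its two vectors are nonzero near $s=0$. So it defines a meromorphic map $G:\Sigma_1\to Y$. A meromorphic map from a Riemann surface to a projective variety is holomorphic.

Near $s=0$ we have $G(s)=f_3(t_3(s,t))$. Thus $G$ is nonconstant, and its lift is a holomorphic map $\hat G:\Sigma_1\to\Sigma_3$ extending $s\mapsto t_3(s,t)$.

Exchange the indices 1 and 3, keeping the same value of $t_2$. We obtain a holomorphic map $\Sigma_3\to\Sigma_1$ extending the local inverse. Both compositions are the identity on a nonempty open set, hence everywhere. ∎

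### 3.3 Uniformization produces the form

Let $\Omega_i\to\Sigma_i$ be the universal covering, where $\Omega_i$ is the Riemann sphere, the plane or the unit disc. A local inverse of this covering gives a new local parameter $z_i$ on $V_i$, which we may take to be finite.

The isomorphisms of Lemma 7 lift to isomorphisms $\Omega_i\to\Omega_k$, and these are Möbius transformations. We can choose each lift to agree with the local map $z_i\mapsto z_k$ at one point, and it then agrees near that point.

Write $(x,y,z)=(z_1,z_2,z_3)$. The collinearity relation now has the form $z=F(x,y)$, where $F$ is holomorphic on a bidisc and is a Möbius transformation in each variable separately.

Fix distinct small values $x_1,x_2,x_3$ in the domain of $x$. Invariance of the cross-ratio gives
$$\operatorname{cr}\big(F(x,y),F(x_1,y),F(x_2,y),F(x_3,y)\big)=\operatorname{cr}(x,x_1,x_2,x_3).$$
Each $F(x_\nu,y)$ is rational in $y$, so $F$ is rational. Write $F=P/Q$ with $P,Q$ coprime polynomials. For general $y$, the polynomials $P(\cdot,y)$ and $Q(\cdot,y)$ remain coprime. Hence $P$ and $Q$ have degree at most one in $x$, and likewise in $y$.

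The collinearity surface $S=\{z=F(x,y)\}$ therefore lies in the zero set of the polynomial
$$R=zQ-P,$$
which has degree at most one in each variable. On $S$ we have $R_z=Q$, $R_x=-QF_x$ and $R_y=-QF_y$. None of these vanishes identically.

Write $R=\alpha+\beta y+\gamma z+\delta yz$, with coefficients depending on $x$. Then
$$R_yR_z-RR_{yz}=\beta\gamma-\alpha\delta=:q_1(x)$$
depends on $x$ alone. By symmetry, on $S$ we have
$$R_yR_z=q_1(x),\qquad R_xR_z=q_2(y),\qquad R_xR_y=q_3(z),$$
with nonzero polynomials $q_i$. Dividing the identity $dR|_S=0$ by $R_xR_yR_z$ gives
$$\frac{dx}{q_1(x)}+\frac{dy}{q_2(y)}+\frac{dz}{q_3(z)}=0\qquad\text{on }S.$$

Move $H_0$ away from the zeros of the $q_i$. The forms $dz_i/q_i(z_i)$ are then holomorphic and nonzero on the $V_i$, and their trace is zero. The same holds for their images on the $\tilde V_i$. By the Abel-inverse theorem, $V$ and $\tilde V$ lie on cubics. This proves Theorem 1. ∎

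**Remark 8.** We can now list the exceptional equivalences. On a cubic, integrating a generator of $\omega_C$ gives parameters $u_i$, vanishing at $H_0$, with $u_1+u_2+u_3=0$. If $\sum g_i(u_i)\,du_i=0$, then $g_1(u_1)=g_2(u_2)=g_3(u_3)$, so all the $g_i$ equal one constant. Thus the triple of forms with zero trace is unique up to a common factor. The equivalences between two 3-arcs on cubics are exactly the maps $\tilde u_i=\kappa u_i$, with $\kappa\in\mathbb C^*$.

## 4. Proof of Theorem 2

We show that a non-projective $\phi$ forces all the data to be analytic.

For local arguments we use affine coordinates $(x,y)$ centred at a point of $U$, and affine coordinates centred at its image. We choose them so that the slopes $m_i$ and $\tilde m_i$ of the leaves are finite. The letter $C$ denotes a constant that may change from one occurrence to the next.

### Step 1. The slopes and $\phi$ are locally Lipschitz

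Suppose that the disc $B_{2r}$ about the origin lies in $U$, and let $P,P'\in B_r$. The lines of one foliation through $P$ and $P'$ either coincide or do not meet in $B_{2r}$. Their angle $\vartheta$ therefore satisfies $r\sin\vartheta\le|P-P'|$. So the $m_i$ are locally Lipschitz, and so are the $\tilde m_i$.

The intercept $t_i=y-m_i(x,y)x$ is a first integral of the $i$-th foliation. On $B_r$ it differs from the linear form $y-m_i(0)x$ by a function with Lipschitz constant $O(r)$. Hence each pair $(t_i,t_j)$ is a bi-Lipschitz coordinate system near the origin. The same holds for the $\tilde t_i$.

We have $\tilde t_i\circ\phi=h_i\circ t_i$, where each $h_i$ is continuous and injective, hence monotone. By Lebesgue's theorem, $h_1$ is differentiable at some $s_0$, as close to 0 as we like. Thus
$$|h_1(s)-h_1(s_0)|\le C|s-s_0|$$
for all $s$ in a fixed compact interval about 0.

We transport this estimate along the leaves, as in the rigidity theory of smooth webs (compare [DJ]). Given small $u,u'$, define points $P,P'$ by
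$$t_1(P)=s_0,\quad t_3(P)=u,\qquad t_2(P')=t_2(P),\quad t_3(P')=u'.$$
Then
$$|h_3(u)-h_3(u')|\le C|\phi(P)-\phi(P')|\le C|h_1(t_1(P'))-h_1(s_0)|\le C|P-P'|\le C|u-u'|.$$
So $h_3$ is Lipschitz near 0. By symmetry so are $h_1$ and $h_2$, and hence so is $\phi$.

### Step 2. The map $\phi$ is a $C^\infty$ diffeomorphism

Put $w_i=(1,m_i)$ and $\theta_i(v)=v_2-(\tilde m_i\circ\phi)\,v_1$ for $v\in\mathbb R^2$. Both $w_i$ and $\theta_i$ are Lipschitz, and both are *constant along the leaves of the $i$-th foliation*.

For $k\ge1$, define a linear operator on $\mathbb R^2$-valued functions by
$$L_k\psi=\Big(\theta_i\big(D^k\psi(w_i,\dots,w_i)\big)\Big)_{i=1,2,3}.$$
Its symbol at a covector $\xi\ne0$ is $v\mapsto(\xi(w_i)^k\theta_i(v))_i$. This map is injective, because $\xi(w_i)\neq0$ for at least two indices and any two of the $\theta_i$ are independent.

We prove by induction on $k$ that
$$\phi\in H^k_{\rm loc}\quad\text{and}\quad L_k\phi=0\ \text{ almost everywhere}.\tag{2}$$
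Here $H^k$ is the $L^2$ Sobolev space. For $k=1$, (2) holds because $\phi$ is Lipschitz and maps leaves to leaves.

Assume (2). Freezing the coefficients at a point and using Plancherel's theorem gives
$$\|D^k\psi\|_{L^2}\le C\|L_k\psi\|_{L^2}\tag{3}$$
for all $\psi\in H^k$ supported in a sufficiently small disc about that point. The error from freezing is absorbed because the coefficients are continuous.

Take $\psi=\chi\phi$, with $\chi$ a smooth cutoff supported in that disc. By (2), $L_k\psi$ involves only derivatives of $\phi$ of order less than $k$, with Lipschitz coefficients. Thus $L_k\psi\in H^1$. For difference quotients $\delta_e$ with small increment $e$, we have
$$L_k(\delta_e\psi)=\delta_e(L_k\psi)-(\delta_eL_k)\,\psi(\cdot+e),$$
where $\delta_eL_k$ is obtained by taking difference quotients of the coefficients. The right side is bounded in $L^2$ as $e\to0$. By (3), $\phi\in H^{k+1}_{\rm loc}$.

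We may now apply $w_i\cdot\nabla$ to the $i$-th component of the equation $L_k\phi=0$. Its coefficients are constant in the direction $w_i$, so the result is the $i$-th component of $L_{k+1}\phi=0$. This completes the induction.

By the Sobolev embedding theorem, $\phi$ is smooth. The same argument applies to $\phi^{-1}$.

### Step 3. Analyticity where the characteristic cubic is nonzero

Analyticity for smooth webs is due to Agafonov [A2]. We give a short direct proof.

Following Kasner [K], consider the binary cubic form
$$c(w)=\det\big(D\phi(w),D^2\phi(w,w)\big).$$
A segment with direction $w$ is mapped into a line if and only if $c(w)=0$ along it. Hence
$$c(1,m)=\lambda\,(m-m_1)(m-m_2)(m-m_3),\qquad\lambda=\det(\phi_y,\phi_{yy}).\tag{4}$$
If $c$ vanishes everywhere, then $\phi$ is projective. Assume from now on that $c\ne0$ at some point.

Near that point the $m_i$ are simple roots of (4). They are therefore analytic functions of the 2-jet $j^2\phi$. Since $\phi$ maps leaves into lines, we also have
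$$\eta_i\big(D^3\phi(w_i,w_i,w_i)\big)=0,\qquad \eta_i=\det\big(D\phi(w_i),\cdot\,\big).$$
Apply all partial derivatives of order five to these three equations. The result is a system of 18 linear equations for the 18 components of $D^8\phi$. Its coefficients and right sides are analytic functions of $j^7\phi$.

This system is invertible. A solution of the homogeneous system at a point is an $\mathbb R^2$-valued form $\psi$ of degree 8 such that
$$\partial_i^3g_i=0\qquad(i=1,2,3).$$
Here $g_i=\eta_i(\psi)$, and $\partial_i$ is differentiation along $w_i$, with $\eta_i$ and $w_i$ frozen at the point. The form $g_1$ is a linear combination of $g_2$ and $g_3$. So it is annihilated by both $\partial_1^3$ and $\partial_2^3\partial_3^3$. Two coprime binary forms of degrees 3 and 6 generate all forms of degree 8, since their resultant is nonzero. Hence all derivatives of order 8 of $g_1$ vanish, and $g_1=0$. Likewise $g_2=0$, so $\psi=0$.

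Consequently $J=j^7\phi$ satisfies equations $J_x=\Psi_1(J)$ and $J_y=\Psi_2(J)$, with $\Psi_1,\Psi_2$ analytic. Put the point at the origin. Then $J(x,y)$ is the value at time 1 of the solution of
$$\dot Z=x\Psi_1(Z)+y\Psi_2(Z),\qquad Z(0)=J(0,0).$$
This value depends analytically on the small parameters $(x,y)$. So $\phi$ and the $m_i$ are analytic near the point.

### Step 4. Analyticity on all of $U$

Let $O$ be the set of points near which $\phi$ and the three foliations are analytic and at which the germ of $\phi$ is not projective. This set is open, and it is nonempty by Step 3.

Suppose that $O\ne U$. Working in a small convex chart about a boundary point of $O$, we find an open disc $D\subset O$ with a boundary point $q\in U\setminus O$. At most one leaf through $q$ is tangent to $\partial D$. We may assume that the leaves of the first two foliations through $q$ enter $D$.

For $i=1,2$, choose a point $(x_i,y_i)\in D$ on the $i$-th leaf through $q$. The nearby leaves are
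$$y=s+M_i(s)(x-x_i),\tag{5}$$
with $M_i$ analytic near $y_i$. Their images lie on lines $\tilde\ell_i(s)$ that depend analytically on $s$, because $\phi$ is analytic on $D$.

Near $q=(x_q,y_q)$, equation (5) is solved by the Lipschitz function
$$s_i(x,y)=y-m_i(x,y)(x-x_i).$$
The function $s\mapsto s+M_i(s)(x_q-x_i)$ thus has a Lipschitz right inverse, so its derivative at $y_i$ is nonzero. By the implicit function theorem, $s_i$ is analytic near $q$. It follows that $m_1$, $m_2$ and
$$\phi=\tilde\ell_1(s_1)\cap\tilde\ell_2(s_2)$$
are analytic near $q$.

The germ of $\phi$ at $q$ is not projective, since every neighbourhood of $q$ meets $O$. So the analytic germ $\lambda$ in (4) is nonzero. Comparing the coefficients of $m^2$ in (4) shows that $\lambda m_3$ is analytic near $q$.

Choose a short segment through $q$, transverse to the third leaf, on which $\lambda\not\equiv0$. On this segment $m_3$ is meromorphic and continuous, hence analytic. Since $m_3$ is constant along its leaves, the implicit function theorem shows that it is analytic near $q$. Thus $q\in O$, a contradiction.

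### Step 5. Conclusion

We have shown that $O=U$. Complexify the webs and $\phi$ at one point, and apply Theorem 1. We obtain a nonzero cubic form that vanishes on the three web lines through every nearby point. Replacing it by its real or imaginary part, we may take it to be real. By analyticity and connectedness, it vanishes on all lines of the web on $U$. The same argument applies to $\phi^{-1}$. ∎

## 5. Higher dimensions

### 5.1 General position

Choose local parameters $t_i$ on the branches, and lift the points $p_i=p_i(t_i)$ to $\mathbb C^{n+1}$. At a hyperplane $H$, a set of differentials $dt_i$ is linearly independent exactly when the corresponding points $p_i(H)$ are. The following is a local version of the classical general position lemma.

**Lemma 9.** *Let $V$ be a nondegenerate $N$-arc. For $H$ in a dense open set, any set of at most $n$ of the points $p_i(H)$ is linearly independent.*

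*Proof.* Otherwise some minimal set of at most $n$ points is dependent for all $H$. After relabelling and shrinking,
$$p_0=\alpha_1p_1+\dots+\alpha_rp_r,\qquad 2\le r\le n-1,$$
with $p_1,\dots,p_r$ independent and all $\alpha_l\ne0$. Complete $t_1,\dots,t_r$ to a coordinate system.

Differentiating in $t_1$ and $t_2$ shows that $p_1'$ and $p_2'$ are both multiples of $p_0'$ modulo $\langle p_1,\dots,p_r\rangle$. Thus the $r+2\le n+1$ vectors $p_1,p_1',p_2,p_2',p_3,\dots,p_r$ are dependent for all $(t_1,\dots,t_r)$ in a polydisc.

Fix $t_1$. We can choose $t_2$ so that the first four vectors are independent. Otherwise the projection of $V_2$ from the tangent line $\langle p_1,p_1'\rangle$ would be constant, and $V_2$ would lie in a plane, although $n\ge3$. By nondegeneracy we can then choose $t_3,\dots,t_r$ successively so that all $r+2$ vectors are independent. This is a contradiction. ∎

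### 5.2 Proof of Theorem 3

Move $H_0$ so that the conclusion of Lemma 9 holds for both arcs. Select $n+1$ of the branches and index them by $I=\{0,\dots,n\}$.

For a three-element subset $T\subset I$, a *$T$-plane* is a common fibre of the maps $p_l$, $l\in I\setminus T$. The $T$-plane through $H$ is an open piece of the plane of hyperplanes containing
$$\Lambda_H=\langle p_l(H):l\in I\setminus T\rangle\simeq\mathbb P^{n-3}.$$
For $n=2$, $\Lambda_H$ is empty.

The map $\phi$ takes $T$-planes to $T$-planes. Its restriction to a $T$-plane is an equivalence of plane 3-arcs. These are obtained by projecting $(V_i)_{i\in T}$ from $\Lambda_H$, and $(\tilde V_i)_{i\in T}$ from $\tilde\Lambda_{\phi(H)}$.

In affine charts, put $\Pi(v)=(D\phi)^{-1}D^2\phi(v,v)$. The map $\phi$ is projective if and only if $\Pi(v)\wedge v\equiv0$, and the same criterion applies on a $T$-plane. Call $T$ *active* if $\phi$ is non-projective on some $T$-plane. By analyticity, $\phi$ is then non-projective on the $T$-plane through $H$ for all $H$ in a dense open set.

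**Step 1. Every index of $I$ belongs to an active triple, and $N=n+1$.**

Since $\phi$ maps the leaves $t_j=\text{const}$ into hyperplanes, the quadratic form $dt_j(\Pi(v))$ vanishes on $\ker dt_j$. Hence
$$dt_j(\Pi(v))=dt_j(v)\,\mu_j(v)$$
for some linear form $\mu_j$. Let $e_1,\dots,e_n$ be the basis dual to $dt_1,\dots,dt_n$.

If $\{0,j,k\}$ is inactive, then $\Pi(v)$ is proportional to $v$ on $\langle e_j,e_k\rangle$. None of $dt_0,dt_j,dt_k$ vanishes identically on that plane, so $\mu_0=\mu_j=\mu_k$ there. If all triples containing 0 were inactive, we would get $\mu_j(e_k)=\mu_0(e_k)$ for all $j,k\ge1$. Then $\Pi(v)=\mu_0(v)v$, and $\phi$ would be projective. So 0 belongs to an active triple, and by symmetry so does every index.

If $N\ge n+2$, each $T$-plane carries four pairwise transverse linear foliations that $\phi$ maps to linear foliations. The binary cubic form $\Pi(v)\wedge v$ then has four distinct roots, so it vanishes. No triple would be active. Hence $N=n+1$.

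For $n=2$, Theorem 1 now finishes the proof: the cubic has no line as a component, so it is irreducible. Assume from now on that $n\ge3$.

**Step 2. The arc $V$ lies on an irreducible curve of degree $n+1$.**

Let $T$ be active, and let $C_T$ be the Zariski closure of $\bigcup_{i\in T}V_i$. By Theorem 1, for general $H$ the set $C_T$ lies in the cone with vertex $\Lambda_H$ over a plane cubic. The line defined by $H$ meets this cubic exactly at the images of the three points $p_i(H)$, $i\in T$. Hence
$$H\cap C_T\subset\bigcup_{i\in T}\langle\Lambda_H,p_i(H)\rangle.\tag{6}$$

The $n-2$ points spanning $\Lambda_H$ move independently on nondegenerate branches. So, for general $H$, the space $\Lambda_H$ is disjoint from any prescribed plane or line.

Suppose that a component of $C_T$ had dimension at least 2. Choose a plane tangent to it at a smooth point, and choose $\Lambda_H$ disjoint from this plane. Projection from $\Lambda_H$ then has rank 2 on the component, so its image cannot lie in a cubic. Therefore $C_T$ is a curve.

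By Step 1, the Zariski closure $C$ of $V$ is the union of the curves $C_T$ with $T$ active. All its components are nondegenerate. Apply Lemma 9 to all the branches of $C$ along a general hyperplane near $H_0$. For general $H$, any $n$ points of $H\cap C$ are then independent.

Each linear space on the right of (6) is spanned by $n-1$ points of $H\cap C$, so it contains no other point of $H\cap C$. It follows that
$$H\cap C=\{p_0(H),\dots,p_n(H)\},$$
and $\deg C=n+1$. Each component has degree at least $n$, so $C$ is irreducible. Likewise, $\tilde V$ lies on an irreducible curve $\tilde C$ of degree $n+1$.

**Step 3. Both curves have arithmetic genus one.**

By Castelnuovo's bound [H], an integral nondegenerate curve of degree $n+1$ in $\mathbb P^n$ has arithmetic genus at most one. If one of $C,\tilde C$ has genus one, Abel's theorem gives nonzero forms with zero trace. The equivalence transports them to the other arc, and the Abel-inverse theorem shows that the other curve has genus one too. It remains to exclude the case where both curves are isomorphic to $\mathbb P^1$.

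Suppose we are in that case. Fix an active triple $T$ and a general $H$. Projection from $\Lambda_H$ is given on $C$ by a net of degree 3, and it maps $C$ birationally onto a nodal or cuspidal cubic.

A generator of the dualizing sheaf of this cubic pulls back to $dz/z$ or $dz$, in a suitable coordinate on $C$ and up to a constant. Let $\xi_H$ be the dual holomorphic vector field on $C$. Its zero divisor $Z_H$ has degree 2, and the projection contracts the scheme $Z_H$ to the singular point. The line spanned by $Z_H$ must therefore meet $\Lambda_H$.

Choose another general $H'$ such that $\Lambda_{H'}$ misses this line. Then $Z_{H'}\ne Z_H$, so $\xi_H$ and $\xi_{H'}$ are linearly independent.

By Remark 8, the three maps $h_i$, $i\in T$, carry $\xi_H$ to one and the same global vector field on $\tilde C$. The same holds for $\xi_{H'}$. It therefore holds for every element of the Lie algebra generated by $\xi_H$ and $\xi_{H'}$.

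This is a subalgebra of $\mathfrak{sl}_2(\mathbb C)$ of dimension at least 2. So it contains $\partial_z$ and $z\partial_z$ for some projective coordinate $z$ on $C$. Their images $\alpha,\beta$ on $\tilde C$ satisfy $[\alpha,\beta]=\alpha\neq0$. Hence $\alpha=\partial_w$ and $\beta=w\partial_w$ for some projective coordinate $w$ on $\tilde C$. Taking ratios gives $w\circ h_i=z$ for all $i\in T$.

Thus the three maps $h_i$ are restrictions of a single isomorphism $g:C\to\tilde C$. A $T$-plane embeds linearly in the space $|\mathcal O_{\mathbb P^1}(3)|$ of divisors on $C$, by
$$H\mapsto\sum_{i\in T}p_i(H),$$
and similarly for $\tilde C$. Under these embeddings, $\phi$ is the restriction of the projective linear map $g_*$ on divisors. So $\phi$ is projective on every $T$-plane, which contradicts the choice of $T$. This proves Theorem 3. ∎

**Proof of Corollary 4.** An isomorphism of the diagrams forces $\dim|L|=\dim|\tilde L|=:n$. Embed both surfaces in $\mathbb P^n$ by their complete linear systems. Then $V$ and $\tilde V$ become equivalent nondegenerate $N$-arcs with $N\ge n+1$.

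Since $V$ lies on no algebraic curve, Theorem 3 shows that the equivalence is induced by a projective transformation $g$. As $V$ is Zariski dense in $X$, we have $g(X)\subset\tilde X$. Equality holds because both are irreducible surfaces. ∎

### 5.3 Sharpness

On an irreducible nondegenerate curve of degree $n+1$ and arithmetic genus one, Abel's theorem writes the incidence relation as $u_0+\dots+u_n=0$. So any two $(n+1)$-arcs on such curves are equivalent, even when the curves are not isomorphic. The exceptions in Theorem 3 therefore all occur.

For $n\ge3$, nondegeneracy cannot be dropped. Let $A$ be a general square matrix of size $n+1$, and put
$$M(t)=\operatorname{diag}(t_0,\dots,t_n)+A.$$
The columns of $M(t)$ parametrize $n+1$ pairwise disjoint lines in $\mathbb P^n$, and so do its rows. Both systems have the incidence relation $\det M(t)=0$. Near a general point of this hypersurface they are therefore equivalent $(n+1)$-arcs. If this equivalence were projective, there would be an invertible diagonal matrix $D$ with $DA=A^{\mathsf T}D$. That would force $a_{01}a_{12}a_{20}=a_{10}a_{21}a_{02}$, which fails for general $A$.
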